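\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\title{Intrinsic volumes of Finsler manifolds.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\def\RR{\mathbb{R}}\def\eps{\varepsilon}\def\pt{\partial}
\def\cf{{\cal F}}\def\cp{{\cal P}}\def\cb{{\cal B}}
\def\Sym{\operatorname{Sym}}\def\qed{ Q.E.D.}
\swapnumbers
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}
\begin{document}
\maketitle\setcounter{section}{-1}
\begin{abstract}
Intrinsic volumes are constructed on every reversible Finsler manifold. These smooth valuations extend the Holmes--Thompson volumes of submanifolds. They specialize to the Lipschitz--Killing curvatures on Riemannian manifolds and to the Holmes--Thompson intrinsic volumes on normed spaces. Weyl's principle is known to fail for general Finsler isometric immersions. We prove it for a class of immersions which contains all Riemannian and all totally geodesic ones, and we show that every closed Finsler manifold has an embedding of this class into a normed space.
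\end{abstract}
\tableofcontents

\section{Introduction.}\setcounter{subsection}{1}
A Riemannian manifold carries canonical valuations $\mu_0,\mu_1,\dots$, called intrinsic volumes or Lipschitz--Killing curvatures. Two classical theorems produce them. By Nash's theorem \cite{nash} the manifold embeds isometrically into a Euclidean space. By Weyl's theorem \cite{weyl} the restrictions of the Euclidean intrinsic volumes are the same for all such embeddings.

Smooth normed spaces also have intrinsic volumes. They extend the Holmes--Thompson volumes of subspaces, and they come from the work of Schneider and Wieacker \cite{sw}, \'Alvarez Paiva and Fernandes \cite{af}, and Bernig \cite{bernig}. This raises the problem of finding a theory for Finsler manifolds which contains both cases.

Burago and Ivanov \cite{bi} proved that Finsler manifolds can be embedded isometrically, at least locally, into normed spaces. Fu (\cite{barcelona}, p.~107) conjectured the corresponding version of Weyl's theorem, which would have solved the problem. Faifman and Wannerer \cite{fw} confirmed the conjecture for $\mu_{n-1}$ and $\mu_n$ on $n$-dimensional manifolds, and hence for surfaces. They also proved weak forms of it, in which the immersion is fixed and the ambient norm varies. But they showed that the conjecture is false in every dimension $n\geq3$. Faifman and Hofst\"atter \cite{fh} later proved an extension theorem for fields of valuations on tangent spaces, but their extensions depend on arbitrary choices. To our knowledge, no construction for general Finsler manifolds has been available.

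In this article we give one. We single out a class of isometric immersions of Finsler manifolds, which we call {\itshape Gaussian} (Definition \ref{gaussian}). For a normed target space the class is given by finitely many equations on the second fundamental form, one of which is the Gauss equation (Remark \ref{explicit}). For a Euclidean target all these equations hold automatically. Both classical theorems extend to this class.

\begin{theorem}\label{weyl}
Let $e_j\colon M\to(V_j,\Phi_j)$, $j=1,2$, be Gaussian immersions of a Finsler manifold into Minkowski spaces. Then $e_1^*\mu_k^{\Phi_1}=e_2^*\mu_k^{\Phi_2}$ for all $k$.
\end{theorem}

\begin{theorem}\label{nash}
Every compact subset of a Finsler manifold has a neighborhood which admits a Gaussian embedding into a Minkowski space. In particular every closed Finsler manifold admits one.
\end{theorem}

Together they give the main result. Write $V^\infty(M)$ for the algebra of smooth valuations on $M$, and $\omega_k$ for the volume of the Euclidean unit $k$-ball.

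\begin{theorem}\label{main}
There is exactly one way to assign valuations $\mu_k^M\in V^\infty(M)$, $k\geq0$, to all Finsler manifolds $M$ so that

(a) on Minkowski spaces they are the Holmes--Thompson intrinsic volumes;

(b) $e^*\mu_k^M=\mu_k^N$ for every Gaussian immersion $e\colon N\to M$.

\noindent These valuations have the following properties.

(1) On a Riemannian manifold they are the Lipschitz--Killing curvatures.

(2) They are preserved by all totally geodesic isometric immersions, in particular by local isometries.

(3) The restriction of $\mu_k^M$ to any $k$-dimensional submanifold is its Holmes--Thompson volume.

(4) $\mu_0^M=\chi$ and $(\mu_1^M)^k=2^{-k}k!\,\omega_k\,\mu_k^M$. Moreover $\mu_k^M=0$ for $k>\dim M$.

(5) If $P\subset M$ is a compact submanifold with boundary and $\dim P-k$ is odd, then $\mu_k^M(P)=\frac12\mu_k^M(\pt P)$.
\end{theorem}

We also obtain an integral formula for $\mu_k^M$ in terms of the metric alone (Subsection \ref{complements}).

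Several of our tools have predecessors. The use of two odd variables in Section \ref{s-gauss} comes from the supersymmetric treatment of the Chern--Gauss--Bonnet theorem; see e.g. \cite{be}. The valuations of Section \ref{s-weyl} imitate the Kac--Rice formulas of \cite{at}, with complex measures in place of probabilities. In Section \ref{s-nash} we embed the manifold by means of $1$-Lipschitz functions, in the spirit of \cite{bi}, and we use a symmetric variant of Ghomi's convex extension theorem \cite{ghomi}. Theorem \ref{main} is proved in Section \ref{s-main}.

\section{Background.}
Everything in this section is known. Subsection \ref{b-finsler} concerns Finsler metrics, Subsection \ref{b-val} valuations, and Subsection \ref{b-odd} anticommuting variables. Repeated indices are summed throughout.

\subsection{Finsler manifolds.}\label{b-finsler}
A {\itshape Minkowski space} $(V,\Phi)$ is a finite dimensional real normed space whose unit sphere is smooth and has positive Gauss curvature. A {\itshape Finsler metric} on $M$ is a function $F$ on $TM$, smooth off the zero section, which makes each tangent space a Minkowski space. Thus all our metrics are reversible. The dual metric is denoted by $F^*$.

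The Holmes--Thompson volume of an $n$-dimensional $M$ is the measure $\omega_n^{-1}\operatorname{vol}\{\xi: F^*(x,\xi)\leq1\}\,dx$. For $0\ne w\in T_xM$ put
$$p_i=\frac{\pt F}{\pt w^i},\qquad g_{ij}=\frac12\frac{\pt^2F^2}{\pt w^i\pt w^j},\qquad w^\perp=\ker p(x,w).$$
Let $\ddot x^i+2G^i(x,\dot x)=0$ be the equation of geodesics. The Berwald connection and its horizontal curvature are given by (see \cite{shen})
\begin{gather*}
\Gamma^i_{jk}=\frac{\pt^2G^i}{\pt w^j\pt w^k},\qquad
\delta_k=\frac{\pt}{\pt x^k}-\Gamma^m_{kj}w^j\frac{\pt}{\pt w^m},\\
R_{ijkl}=g_{im}\big(\delta_k\Gamma^m_{jl}-\delta_l\Gamma^m_{jk}+\Gamma^m_{kr}\Gamma^r_{jl}-\Gamma^m_{lr}\Gamma^r_{jk}\big).
\end{gather*}
The $\Gamma^i_{jk}$ transform as Christoffel symbols, and $R$ is a tensor. Both are even and homogeneous of degree $0$ in $w$, and $\delta_kF=0$. In the Riemannian case they are the Levi-Civita connection and the Riemann tensor. On a Minkowski space they vanish in linear coordinates. For a function $f$ and $B\in\Sym^2T_xM$ we write
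$$\nabla^2_wf(B)=(\pt_i\pt_jf-\Gamma^k_{ij}\pt_kf)B^{ij},\qquad R_w(B,B)=R_{ijkl}B^{ik}B^{jl}.$$

\subsection{Valuations.}\label{b-val}
Let $\cp(M)$ be the family of compact submanifolds with corners, of any dimension, of an $n$-dimensional manifold $M$. The characteristic cycle $CC(P)\subset T^*M$ consists of the pairs $(x,\xi)$ such that $x\in P$ and $\xi\geq0$ on the tangent cone $T_xP$. In a chart where $P$ is a convex cone, $CC(P)$ is oriented by the map $(x,\xi)\mapsto x-\xi$.

Let $\omega$ be a smooth $n$-form on $T^*M$, twisted by the orientation bundle of $M$, whose support is proper over $M$. Then $P\mapsto\int_{CC(P)}\omega$ is a smooth valuation \cite{part2}. The same holds if $\omega$ is only of Schwartz class along the fibers, as one sees by integrating first along rays.

Smooth valuations form a sheaf, and on a vector space they are determined by their values on convex bodies \cite{part2}. They form a commutative algebra with unit $\chi$ \cite{part3}, and pull-back under an immersion is an algebra homomorphism \cite{integral}. From \cite{part4} we need two facts.

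$\bullet$ The canonical filtration satisfies $W_i\cdot W_j\subset W_{i+j}$ (Theorem 3.1.1 there). Here $W_1$ consists of the valuations vanishing on points, and $W_{n+1}=0$.

$\bullet$ The Euler--Verdier involution $\sigma$ commutes with restriction to submanifolds, and $(\sigma\phi)(P)=(-1)^{\dim P}(\phi(P)-\phi(\pt P))$ (Lemmas 4.1.1 and 4.1.2 there).

By Klain's theorem \cite{klain}, an even, $k$-homogeneous, translation invariant continuous valuation is determined by its restrictions to $k$-dimensional subspaces. The {\itshape Holmes--Thompson intrinsic volume} $\mu_k^\Phi$ of a Minkowski space is the valuation of this kind whose restrictions are the Holmes--Thompson volumes. It is smooth, and by \cite{bernig} (see also \cite{fw}, Section 2)
\begin{equation}\label{flat}
(\mu_1^\Phi)^k=2^{-k}k!\,\omega_k\,\mu_k^\Phi,\qquad\sigma\mu_k^\Phi=(-1)^k\mu_k^\Phi.
\end{equation}

\subsection{Anticommuting variables.}\label{b-odd}
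Let $\Lambda=\Lambda_0\oplus\Lambda_1$ be a finitely generated real exterior algebra, split into its even and odd parts. Let $\mathfrak m$ be its ideal of nilpotent elements. The {\itshape body} of an element is its image in $\Lambda/\mathfrak m=\RR$.

A smooth map on an open set $U\subset\RR^n$ can be evaluated at any $x\in\Lambda_0^n$ with body in $U$. One uses its Taylor series, which terminates. This operation respects composition and commutes with parity preserving automorphisms of $\Lambda$. In particular, identities between smooth functions remain true for such arguments.

For $\psi,\bar\psi\in\Lambda_1^n$ put
\begin{equation}\label{B}
B^{ij}=\tfrac12(\bar\psi^i\psi^j+\bar\psi^j\psi^i).
\end{equation}
The total symmetrization of $\bar\psi^i\psi^j\bar\psi^k\psi^l$ is zero, so
\begin{equation}\label{cyclic}
B^{ij}B^{kl}+B^{ik}B^{jl}+B^{il}B^{jk}=0.
\end{equation}

\section{Gaussian immersions.}\label{s-gauss}
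In Subsection \ref{jets} a Finsler metric is extended from tangent vectors to certain objects of second order. In Subsection \ref{examples} we consider the immersions which preserve this extension.

\subsection{The length of a super-jet.}\label{jets}
Adjoin two further odd generators $\theta,\bar\theta$ to $\Lambda$. A {\itshape super-jet} in a chart $U$ is an expression
$$X=x+\theta\psi+\bar\theta\bar\psi+\theta\bar\theta v,\qquad x,v\in\Lambda_0^n,\quad\psi,\bar\psi\in\Lambda_1^n,$$
where the body of $x$ lies in $U$ and the body of $v$ is not zero. The algebra $\Lambda$ is arbitrary, and $B$ is defined by (\ref{B}). An immersion $e$ takes $X$ to the super-jet
\begin{equation}\label{push}
e(X)=e(x)+\theta\,de(\psi)+\bar\theta\,de(\bar\psi)+\theta\bar\theta\big(de(v)+\pt_i\pt_je\,B^{ij}\big).
\end{equation}
Hence super-jets make sense on manifolds.

For $\eps,\bar\eps\in\Lambda_1$ the substitution $\theta\mapsto\theta+\eps$, $\bar\theta\mapsto\bar\theta+\bar\eps$ will be called a {\itshape shift}. Shifts form a group and commute with immersions. They act by
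\begin{equation}\label{shift}
(x,\psi,\bar\psi,v)\mapsto(x+\eps\psi+\bar\eps\bar\psi+\eps\bar\eps v,\ \psi+\bar\eps v,\ \bar\psi-\eps v,\ v).
\end{equation}

Now let $M$ be a Finsler manifold. Since $B$ is nilpotent, the equation
$$w^k=v^k+\Gamma^k_{ij}(x,w)B^{ij}$$
has a unique solution $w$, which is found by iteration. By (\ref{push}), $w,\psi,\bar\psi$ transform as tangent vectors at $x$. The coefficient of $\theta\bar\theta$ in $f(X)$ equals $df(w)+\nabla_w^2f(B)$ for every function $f$. We say that $X$ is {\itshape centered} if
$$p_i(x,w)\psi^i=p_i(x,w)\bar\psi^i=0.$$

\begin{lemma}\label{center}
Every super-jet has exactly one centered shift.
\end{lemma}
{\bf Proof.} Let $F_0>0$ be the body of $F(x,w)$, and let $\eps,\bar\eps\in\mathfrak m^r$ with $r\geq1$. By (\ref{shift}) the shift does not change $x$ or $B$ modulo $\mathfrak m^{r+1}$. Hence it does not change $w$ modulo $\mathfrak m^{r+1}$. It therefore adds $(\bar\eps F_0,-\eps F_0)$ to the pair $(p_i\psi^i,p_i\bar\psi^i)$, modulo $\mathfrak m^{r+1}$.

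Thus if this pair lies in $\mathfrak m^r$, a shift moves it into $\mathfrak m^{r+1}$. This proves existence. If a shift with parameters in $\mathfrak m^r$ takes a centered super-jet to a centered one, then its parameters lie in $\mathfrak m^{r+1}$. This proves uniqueness.\qed

\begin{definition}
The {\itshape length} $\cf_M$ is the unique shift invariant $\Lambda_0$-valued function of super-jets which is given on centered ones by
\begin{equation}\label{length}
\cf_M(X)=\sqrt{F(x,w)^2+\tfrac23R_w(B,B)}.
\end{equation}
\end{definition}

On a Minkowski space $(V,\Phi)$ one has $\cf_V(X)=\Phi(v)$ for every $X$, because shifts do not change $v$.

\subsection{Definition and examples.}\label{examples}
\begin{definition}\label{gaussian}
An immersion $e\colon N\to M$ of Finsler manifolds is {\itshape Gaussian} if $\cf_M(e(X))=\cf_N(X)$ for all super-jets $X$ in $N$.
\end{definition}
Both sides are shift invariant, so it is enough to test centered $X$. Taking $\psi=\bar\psi=0$ shows that a Gaussian immersion is isometric. A composition of Gaussian immersions is Gaussian.

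\begin{remark}\label{explicit}
An immersion $e\colon N\to(V,\Phi)$ is Gaussian if and only if
\begin{equation}\label{gauss}
\Phi\big(de(w)+\nabla^2_we(B)\big)^2=F(x,w)^2+\tfrac23R_w(B,B)
\end{equation}
whenever $\psi,\bar\psi$ lie in $w^\perp$. Let us expand in powers of $B$. The terms of degree at least $\dim N$ vanish identically. Degree $0$ says that $e$ is isometric. Degree $1$ says that the second fundamental form $\nabla_w^2e$, restricted to $w^\perp$, takes values in $de(w)^\perp$. Degree $2$ is a Gauss equation on $w^\perp$. The remaining equations involve derivatives of $\Phi^2$ of order at least $3$.
\end{remark}

\begin{proposition}\label{ex}
(i) Totally geodesic isometric immersions are Gaussian.

(ii) Isometric immersions of Riemannian manifolds are Gaussian.
\end{proposition}
{\bf Proof.} (i) Choose coordinates in which $N$ is a coordinate subspace. Let $a,b,c,d$ be tangential indices and let $\alpha$ be a transversal one. Geodesics of $N$ are geodesics of $M$, so on $TN$ we have $G_M^a=G_N^a$ and $G_M^\alpha=0$.

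Differentiating along $TN$ shows that $\Gamma^\alpha_{bc}=0$ there. It also shows that $p_a$, $\Gamma^a_{bc}$ and $R_{abcd}$ are the same for $M$ and for $N$. Hence a centered super-jet of $N$ is centered in $M$, with the same $w$ and the same length.

(ii) Let $\iota$ be an isometric immersion of a Riemannian manifold into a Euclidean space, and let $h=\nabla^2\iota$ be its second fundamental form. The classical Gauss equation gives
$$R(B,B)=|h(B)|^2-T,\qquad T=\langle h_{il},h_{jk}\rangle B^{ik}B^{jl}.$$
Contracting (\ref{cyclic}) with $\langle h_{il},h_{jk}\rangle$ gives $|h(B)|^2+2T=0$. So $|h(B)|^2=\frac23R(B,B)$. Since $h$ takes normal values, (\ref{gauss}) holds and $\iota$ is Gaussian.

Given $e\colon N\to M$, take such an $\iota$ for $M$ by Nash's theorem. Both $\iota$ and $\iota\circ e$ preserve lengths of super-jets. Hence so does $e$.\qed

\section{The Weyl principle.}\label{s-weyl}
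Here we prove Theorem \ref{weyl}. Subsection \ref{symbols} describes a way of writing valuations in which pull-backs are easy to compute. Subsection \ref{ht} applies it to $\mu_k^\Phi$. The imaginary unit is denoted by $\mathrm i$.

\subsection{Valuations attached to symbols.}\label{symbols}
Let $M$ be any $n$-dimensional manifold. Let $J_x$ be the space of $2$-jets at $x$ of real functions vanishing at $x$. In coordinates a jet is a pair $(\xi,H)$, consisting of the first and second derivatives. The dual space $J_x^*$ consists of pairs $(v,B)$ with $B$ real symmetric, and the pairing is $\xi_iv^i+H_{ij}B^{ij}$. An immersion induces the injective linear map
$$e_*(v,B)=\big(de(v)+\pt_i\pt_je\,B^{ij},\ de\,B\,de^T\big),$$
in agreement with (\ref{push}).

A {\itshape symbol} is a smooth complex function $a$ on the bundle $J^*$ whose support is proper over $M$. It is the fiberwise Fourier transform of a smooth family of Schwartz measures:
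$$a(x,v,B)=\int_{J_x}\exp\big(\mathrm i(\xi_iv^i+H_{ij}B^{ij})\big)\,m(x,\xi,H)\,d\xi\,dH.$$
Define a form on $T^*M$ by
$$\omega_a=\int m(x,\xi,H)\bigwedge_{i=1}^n(H_{ij}dx^j-d\xi_i)\ dH,$$
where the integral is over $H$ only. Under a change of coordinates the forms $H_{ij}dx^j-d\xi_i$ transform like the $\xi_i$, while $m\,d\xi\,dH$ is invariant. So $\omega_a$ is a well defined form, twisted by the orientation bundle. We obtain a smooth valuation
$$[a](P)=\int_{CC(P)}\omega_a.$$

Let $S$ be an open $l$-dimensional face of $P$. Use coordinates $x=(x',x'')$ in which $P$ is a convex cone and $S=\{x''=0\}$. Let $H'$ be the $l\times l$ block of $H$ corresponding to $x'$. On the part of $CC(P)$ over $S$ we have $dx''=0$ and $\xi'=0$. Hence the contribution of $S$ to $[a](P)$ is the integral of the density
\begin{equation}\label{face}
\left(\int_{\xi''\geq0\text{ on }T_xP}\ \int\det H'\ m\big(x,(0,\xi''),H\big)\,dH\,d\xi''\right)dx'.
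\end{equation}

\begin{lemma}\label{symbol-lemma}
(i) For every immersion $e\colon N\to M$ one has $e^*[a]=[a\circ e_*]$.

(ii) The valuation $[a]$ depends only on the values $a(x,v,B)$ with $x,v$ real and $B$ of the form (\ref{B}).
\end{lemma}
{\bf Proof.} (i) We may assume that $N$ is a coordinate subspace and that $P\subset N$. Consider the components of $(\xi,H)$ which have an index transversal to $N$. In (\ref{face}) they occur only in $m$, and they are integrated over their whole range. So $m$ may be replaced by its push-forward under restriction of jets to $N$. The Fourier transform of this push-forward is $a\circ e_*$.

(ii) Let $\psi^j,\bar\psi^j$ be independent generators of $\Lambda$ for $j\leq l$, and let them be zero for $j>l$. Write $\{\cdot\}_l$ for the coefficient of $\prod_{j\leq l}(\bar\psi^j\psi^j)$. Then $\{\exp(\mathrm iH_{ij}B^{ij})\}_l=\mathrm i^l\det H'$. Fourier inversion gives
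\begin{equation}\label{moment}
\int\det H'\ m(x,\xi,H)\,dH=\frac{\mathrm i^{-l}}{(2\pi)^n}\int \exp(-\mathrm i\xi_jv^j)\,\{a(x,v,B)\}_l\,dv.
\end{equation}
The claim follows from (\ref{face}) and (\ref{moment}).\qed

\subsection{Symbols of the Holmes--Thompson valuations.}\label{ht}
Let $k\geq1$. Fix $\eta_k\in C_c^\infty(0,\infty)$ such that $k\omega_k\int\eta_k(r)r^{k-1}dr=(2\pi)^k$. On a Minkowski space $(V,\Phi)$ put, in linear coordinates,
$$a_k(x,v,B)=\frac{\mathrm i^k}{k!}\,\eta_k(\Phi(v))\,\big(g_{ij}(v)B^{ij}\big)^k.$$
We multiply this by a cutoff function of $B$ which equals $1$ near $0$. By Lemma \ref{symbol-lemma}(ii) the cutoff does not affect $[a_k]$.

\begin{proposition}\label{ht-symbol}
One has $[a_k]=\mu_k^\Phi$. The restriction of this valuation to any $k$-dimensional submanifold of $V$ is its Holmes--Thompson volume.
\end{proposition}
{\bf Proof.} Let $N$ be a $k$-dimensional submanifold, with induced metric $F$ and fundamental tensor $g^N$. The restricted symbol vanishes to order $k$ in $B$. So by (\ref{moment}) faces of dimension less than $k$ contribute nothing. The $k$-dimensional faces carry the density
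$$(2\pi)^{-k}\int_{T_xN}\eta_k(F(v))\det g^N(v)\,dv=(2\pi)^{-k}\int_{T_x^*N}\eta_k(F^*(\xi))\,d\xi.$$
Here we substituted $\xi=\frac12\pt_vF^2$. By the choice of $\eta_k$ this is the Holmes--Thompson density.

The valuation $[a_k]$ is even and translation invariant. For a simple convex polytope the coordinates in (\ref{face}) can be taken affine. Since $a_k$ is homogeneous of degree $k$ in $B$ near $B=0$, only the $k$-faces contribute. Thus $[a_k]$ is $k$-homogeneous on simple polytopes, and by continuity on all convex bodies. Klain's theorem finishes the proof.\qed

\medskip
{\bf Proof} of Theorem \ref{weyl}. For $k=0$ both sides equal $\chi$. Let $k\geq1$ and let $e\colon M\to V$ be Gaussian. By Proposition \ref{ht-symbol} and Lemma \ref{symbol-lemma}(i), $e^*\mu_k^\Phi=[a_k\circ e_*]$.

Let $X$ be a super-jet with real $x$ and real $v\neq0$. Put $v'=de(v)+\pt_i\pt_je\,B^{ij}$. Since $e$ is Gaussian, $\Phi(v')=\cf_M(X)$. Differentiating the square of this identity twice in $v$ gives
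$$g(v')(\pt_ie,\pt_je)=\frac12\frac{\pt^2\cf_M^2}{\pt v^i\pt v^j}.$$
Therefore
\begin{equation}\label{intrinsic}
(a_k\circ e_*)(x,v,B)=\frac{\mathrm i^k}{k!}\,\eta_k(\cf_M)\left(\frac12\frac{\pt^2\cf_M^2}{\pt v^i\pt v^j}B^{ij}\right)^k.
\end{equation}
For $v=0$ the left hand side is zero, because $\eta_k$ vanishes near $0$. So these values do not depend on $e$, and Lemma \ref{symbol-lemma}(ii) applies.\qed

\section{The embedding theorem.}\label{s-nash}
This section proves Theorem \ref{nash}. Subsection \ref{peaks} produces the embedding. Subsections \ref{convex} and \ref{norm} produce the norm.

A neighborhood of a compact set is isometric to an open subset of a closed Finsler manifold. To see this, double a larger compact domain and extend $F^2$ by a partition of unity. So we assume that $M$ is closed.

Let $\Sigma\subset TM$ be the unit sphere bundle. For a function $f$ on $M$ let $\ell_f$ be the restriction of $df$ to $\Sigma$. Distances $d(\cdot,\cdot)$ and norms $|\cdot|$ refer to auxiliary Riemannian metrics, and $c,C$ denote positive constants.

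\subsection{Peak functions.}\label{peaks}
Let $s=(x,w)\in\Sigma$. We call $f\in C^\infty(M)$ a {\itshape peak function at $s$} if
\begin{equation}\label{peak}
df_x=p(x,w),\qquad\nabla_w^2f=0\ \text{ at }x,
\end{equation}
and if $s$ is the only maximum point of $\ell_f$ and is non-degenerate. Since $\delta_kF=0$, conditions (\ref{peak}) alone imply that $s$ is a critical point of $\ell_f$, with value $1$. The peak functions at $s$ form a convex set, and their negatives are the peak functions at $-s$.

\begin{lemma}\label{one-peak}
There is a peak function at every $s\in\Sigma$.
\end{lemma}
{\bf Proof.} Choose coordinates centered at $x$ such that $w=\pt_1$, $p(x,w)=dx^1$ and $\Gamma(x,w)=0$. Then $\pt_xF(0,w)=0$, and hence $\pt_xF^*(0,dx^1)=0$.

Put $\nu=F^*(0,\cdot)$. For $t\geq0$ we have $\nu(t\,dx^1+\zeta)\leq t+C|\zeta|$. For $\frac12\leq t\leq1$ and small $\zeta$, Taylor's formula gives $\nu(t\,dx^1+\zeta)\leq t+\zeta_1+C|\zeta|^2$.

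Given $\delta>0$, choose a smooth non-decreasing $u\colon[0,\infty)\to[0,1]$ with $ru'(r)\leq\delta$, such that $u(r)=r$ near $0$ and $u=1$ for large $r$. Put
$$\varphi(y)=y^1\big(1-u(|y|)^2\big).$$
Then $d\varphi=(1-u^2)dy^1+\zeta$, where $\zeta_1\leq0$ and $|\zeta|\leq2\delta u$. Use the second estimate for $\nu$ where $u^2\leq\frac12$, and the first one elsewhere. For small $\delta$ they give
$$\nu(d\varphi)\leq1-u^2/2.$$
Fix such a $\delta$ and let $f(x)=\eps\varphi(x/\eps)$, extended by zero. This function satisfies (\ref{peak}).

On the compact support of $\varphi$ we have $u^2\geq c|y|^2$ and
$$F^*(\eps y,d\varphi(y))-\nu(d\varphi(y))\leq C\eps|y|^2.$$
Near $y=0$ the last estimate follows from $\pt_xF^*(0,dx^1)=0$ and $d\varphi=dy^1+O(|y|^2)$. Away from $0$ it holds because $F^*$ is Lipschitz in $x$.

So for small $\eps$ the function $F^*(df)$ has a unique maximum, at $0$, and this maximum is non-degenerate. The unit spheres of $F$ are positively curved, so the same is true of $\ell_f$ at $s$.\qed

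\begin{lemma}\label{family}
There are a finite dimensional space $E\subset C^\infty(M)$ and a smooth map $\Sigma\to E$, $s\mapsto f_s$, with the following properties. The space $E$ separates points and realizes every $2$-jet at every point. Each $f_s$ is a peak function at $s$, and $f_{-s}=-f_s$.
\end{lemma}
{\bf Proof.} Embed $M$ into some $\RR^q$. The space $E_0$ of restrictions of polynomials of degree at most $2$ separates points and realizes all $2$-jets.

Let $f$ be a peak function at $s_0$. For $s$ near $s_0$ choose $h_s\in E_0$, smooth in $s$ and with $h_{s_0}=0$, so that $f+h_s$ satisfies (\ref{peak}) at $s$. The function $\ell_{f+h_s}$ is $C^2$-close to $\ell_f$. So it has exactly one critical point near $s_0$, and that point is its unique maximum and is non-degenerate. This point must be $s$. Thus $f+h_s$ is a peak function at $s$.

Finitely many such local families cover $\Sigma$. Let $E$ be spanned by $E_0$ and the corresponding functions $f$. Patch the families by a partition of unity on $\Sigma$, and then replace $f_s$ by $(f_s-f_{-s})/2$.\qed

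\subsection{A convex extension lemma.}\label{convex}
\begin{lemma}\label{extension}
Let $K$ be a compact manifold with boundary, equipped with a smooth involution. Let $V$ be a finite dimensional vector space. Let $Y\colon K\to V$ and $f\colon K\to V^*$ be smooth maps, odd under the involution, such that $Y$ has no zeros and
\begin{equation}\label{strict}
\langle f_z,Y(z')-Y(z)\rangle\leq-c\,d(z,z')^2\qquad\text{for all }z,z'\in K.
\end{equation}
Let $K'$ be a non-empty compact subset of the interior of $K$. Then there is a Minkowski norm on $V$ which equals $1$ on $Y(K')$.
\end{lemma}
{\bf Proof.} Fix a Euclidean norm on $V$. For a large constant $L$ put
$$Q(y)=\max_{z\in K}\Big(|y-Y(z)|^2+L\langle f_z,y-Y(z)\rangle\Big).$$
The function $Q$ is even, and $Q(y)-|y|^2$ is convex.

For $y=Y(z')$ the expression being maximized vanishes at $z=z'$. By (\ref{strict}) it is at most $-d(z,z')^2$. Hence $Q=0$ on $Y(K)$. If $z'$ is an interior point, the maximum is unique and non-degenerate. By the implicit function theorem, $Q$ is smooth on a symmetric open set $O\supset Y(K')$.

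Let $Q_\eps$ be the convolution of $Q$ with an even mollifier. Let $\rho\in C_c^\infty(O)$ be even and equal to $1$ on $Y(K')$. The Hessian of $Q_\eps$ is at least $2I$, and $\rho(Q-Q_\eps)\to0$ in $C^2$. So for small $\eps$ the smooth even function $\tilde Q=Q_\eps+\rho(Q-Q_\eps)$ has Hessian at least $I$.

It vanishes on $\pm Y(K')$, hence $\tilde Q(0)<0$. The set $\{\tilde Q\leq0\}$ is the required unit ball.\qed

\subsection{Construction of the norm.}\label{norm}
{\bf Proof} of Theorem \ref{nash}. Take $E$ and $f_s$ from Lemma \ref{family}. Put $V=E^*$, and let $e\colon M\to V$ be the evaluation map. It is an embedding.

Consider the manifold
$$\cb=\{(x,w,B):\ 0\ne w\in T_xM,\ B\in\Sym^2(w^\perp)\},$$
where $B$ is now real. Define $Z\colon\cb\to V$ by
$$Z(x,w,B)=de(w)+\nabla_w^2e(B).$$
This map is odd and homogeneous of degree $1$ in $(w,B)$.

We claim that $Z$ is an immersion along $B=0$. Let $(\dot x,\dot w,\dot B)$ lie in the kernel of its differential. Since $E$ realizes all $2$-jets, the coefficients of the second derivatives of $e$ must vanish:
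$$\tfrac12(\dot x\otimes w+w\otimes\dot x)+\dot B=0.$$
We have $\dot B\in\Sym^2(w^\perp)$ and $w\notin w^\perp$, so $\dot x=0$ and $\dot B=0$. Then $\dot w=0$, which proves the claim.

Fix a Riemannian metric $\gamma$ on $M$. The quadratic form
$$S(B)=(\gamma_{ij}\gamma_{kl}+\gamma_{ik}\gamma_{jl}+\gamma_{il}\gamma_{jk})B^{ij}B^{kl}$$
is positive definite on real $B$. By (\ref{cyclic}) it vanishes on every $B$ of the form (\ref{B}). This lets us gain convexity without disturbing (\ref{gauss}). For a large constant $A$ put
$$D(x,w,B)=\sqrt{F(x,w)^2+\tfrac23R_w(B,B)+A\,S(B)}.$$
The function $D$ is even and homogeneous of degree $1$ in $(w,B)$. Let $K_r\subset\cb$ be given by $F(x,w)=1$ and $|B|\leq r$. For small $r$ the map $Y=Z/D$ is an odd immersion of $K_r$.

By compactness, $\ell_{f_s}(s')\leq1-c\,d(s,s')^2$ for all $s,s'\in\Sigma$. Together with the second condition in (\ref{peak}) this gives
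$$\langle f_s,Z(s',B)\rangle\leq1-c\,d(s,s')^2+C\,d(s,s')|B|\leq1-\tfrac c2d(s,s')^2+C_1|B|^2.$$
The constant $C_1$ does not depend on $A$. Choose $A$, and then $r$, so that $1+(C_1+1)|B|^2\leq D\leq2$ on $K_r$. Then
$$\langle f_s,Y(s',B)\rangle\leq1-\tfrac c4d(s,s')^2-\tfrac12|B|^2.$$
So $\langle f_s,Y\rangle$ has a unique and non-degenerate maximum on $K_r$, at $(s,0)$. In particular $f_s$ is conormal to $Y$ at that point.

Extend $f_s$ to a smooth odd section $z\mapsto f_z$ of the conormal bundle of $Y$. For $z=(s,B)$ with $B$ small, the function $\langle f_z,Y\rangle$ is $C^2$-close to $\langle f_s,Y\rangle$ and is critical at $z$. Hence $z$ is its unique maximum and is non-degenerate. By compactness, (\ref{strict}) holds on $K_{r'}$ for some $r'>0$.

Lemma \ref{extension} and homogeneity now give a Minkowski norm $\Phi$ on $V$ such that
\begin{equation}\label{real}
\Phi\circ Z=D\qquad\text{near }B=0\text{ in }\cb.
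\end{equation}

It remains to check (\ref{gauss}). Let $\Pi$ be the projection of $T_xM$ onto $w^\perp$ along $w$. Substituting $\Pi B\Pi^T$ for $B$ turns (\ref{real}) into an identity between smooth functions of unconstrained variables $(x,w,B)$. Evaluate this identity at a centered super-jet. There $\Pi B\Pi^T=B$ and $S(B)=0$, so we obtain (\ref{gauss}). Thus $e$ is Gaussian.\qed

\section{The intrinsic volumes.}\label{s-main}
We now combine Theorems \ref{weyl} and \ref{nash}, and then record an explicit formula and two remarks on the scope of the result.

\subsection{Existence, uniqueness and properties.}
{\bf Proof} of Theorem \ref{main}. By Theorem \ref{nash}, $M$ is covered by open sets $U$ with Gaussian embeddings $e_U\colon U\to(V_U,\Phi_U)$. Conditions (a) and (b) force
$$\mu_k^M|_U=e_U^*\mu_k^{\Phi_U},$$
which proves uniqueness. By Theorem \ref{weyl} these valuations do not depend on $e_U$ and agree on overlaps. So they glue to an element $\mu_k^M\in V^\infty(M)$. Condition (a) holds because the identity map is Gaussian. Condition (b) holds because Gaussian immersions can be composed.

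Properties (1) and (2) follow from Proposition \ref{ex}, and (3) follows from Proposition \ref{ht-symbol}. The product formula in (4) is the pull-back of (\ref{flat}). Since $\mu_1^M$ vanishes on points, this formula gives $\mu_k^M\in W_k$. Hence $\mu_k^M=0$ for $k>\dim M$.

Finally, (\ref{flat}) gives $\sigma\mu_k^M=(-1)^k\mu_k^M$. When $\dim P-k$ is odd this reads $\mu_k^M(P)=\mu_k^M(\pt P)-\mu_k^M(P)$, which is (5).\qed

\subsection{Complements.}\label{complements}
Formulas (\ref{face}), (\ref{moment}) and (\ref{intrinsic}) express $\mu_k^M(P)$ through the metric alone. For example, if $M$ is closed, $\dim M=n$ and $k\geq1$, then
$$\mu_k^M(M)=\frac{\mathrm i^{\,k-n}}{(2\pi)^nk!}\int_{TM}\left\{\eta_k(\cf_M)\left(\frac12\frac{\pt^2\cf_M^2}{\pt v^i\pt v^j}B^{ij}\right)^k\right\}_ndx\,dv.$$
For a Riemannian metric and $k=n-2$ this is a multiple of the total scalar curvature.

\begin{remark}
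By \cite{fw}, condition (b) cannot be required for all isometric immersions. The uniqueness in Theorem \ref{main} is relative to the class of Gaussian immersions, whose definition uses the Berwald connection. We do not claim that (a) and (1)--(5) alone determine the valuations.
\end{remark}

\begin{remark}
On projective Finsler spaces there are also the Crofton valuations of \cite{bernig}. No theory satisfying (1) can agree with them. Indeed, on the unit round sphere $S^3$ the first Crofton valuation takes the value $2\pi$ on the whole sphere, whereas $\mu_1(S^3)=3\pi$.
\end{remark}

\end{document}
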